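\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,mathrsfs,amssymb}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}{Remark}
\def\tr{\mathop{\rm tr}\nolimits}
\def\sgn{\mathop{\rm sgn}\nolimits}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Thue--Morse and period-doubling Hamiltonians]
{Fractal dimensions and spectral type of the Thue--Morse and period-doubling Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_\omega$ be the Thue--Morse Hamiltonian with coupling $V>0$ and phase $\omega$. Its spectrum has zero Lebesgue measure. We prove that, for every $V$, its density of states is exact-dimensional with dimension one. The spectral measure of $H_\omega$ has dimension one for almost every $\omega$. It has dimension zero for the Thue--Morse sequence itself and for a residual set of $\omega$. We also prove that $H_\omega$ has purely singular continuous spectrum for every $\omega$.

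For the period-doubling Hamiltonian we show that the spectrum has Hausdorff dimension one at every coupling. In both models all time-averaged transport exponents equal one, for every phase.
\end{abstract}

\maketitle

\section{Introduction}

We consider the discrete Schr\"odinger operators
$$
(H_\omega\psi)_n=\psi_{n-1}+\psi_{n+1}+v(\omega_n)\psi_n,\qquad v(a)=V,\quad v(b)=-V,
$$
on $\ell^2(\Z)$. Here $V>0$ is the coupling, and the phase $\omega\in\{a,b\}^{\Z}$ lies in the subshift $\Omega$ generated by one of the two substitutions
$$
\begin{array}{lll}
\zeta(a)=ab,&\zeta(b)=ba&\quad\text{(Thue--Morse)},\\
\zeta(a)=ab,&\zeta(b)=aa&\quad\text{(period-doubling)}.
\end{array}
$$
The subshift is minimal and has a unique invariant probability $\nu$. The spectrum $\Sigma$ of $H_\omega$ does not depend on $\omega$. Let $\mu_\omega$ be the average of the spectral measures of $\delta_0$ and $\delta_1$. It has the maximal spectral type of $H_\omega$. The \emph{density of states} is $\NN=\int\mu_\omega\,d\nu(\omega)$. It has no atoms and its support is $\Sigma$. A measure $\mu$ is \emph{exact-dimensional with dimension $d$} if
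$$
\lim_{r\to0}\frac{\log\mu([E-r,E+r])}{\log r}=d\qquad\text{for $\mu$-a.e. }E.
$$

These two operators and the Sturm Hamiltonians are the classical models of one-dimensional aperiodic order, and the Sturm case is much the best understood. There the spectrum has zero measure \cite{BIST}, and no phase has an eigenvalue \cite{DKL}. Liu, Qu and Wen \cite{LQW} determined the Hausdorff and upper box dimensions of the spectrum for all frequencies and all $V\ge24$. When the geometric means of the partial quotients are bounded, these dimensions decay like $1/\log V$. For the Fibonacci Hamiltonian, Damanik, Gorodetski and Yessen \cite{DGY} proved at every coupling that the density of states is exact-dimensional, with dimension strictly below that of the spectrum. For typical frequencies see Cao and Qu \cite{CQ1,CQ2}.

The same questions have been studied for the other two models since the late 1980s \cite{AP,B,BBG}. In both cases $\Sigma$ has zero Lebesgue measure \cite{BBG,BG}. Damanik \cite{D01} excluded eigenvalues for all phases of the period-doubling Hamiltonian. For the Thue--Morse Hamiltonian, Delyon and Peyri\`ere \cite{DP} excluded them for the Thue--Morse sequence, and Hof, Knill and Simon \cite{HKS} for a residual set of phases. The Thue--Morse sequence has no overlaps, so the usual Gordon argument does not apply. As far as we know, the question has remained open even for almost every phase; see the survey \cite{D07}.

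Concerning dimensions, Liu and Qu \cite{LQ} found a positive lower bound for $\dim_H\Sigma$ in the Thue--Morse case which is independent of $V$. This dimension is also the subject of a recent preprint of Liu and Lv \cite{LL}. Liu, Qu and Yao \cite{LQY1} found dense sets of energies with very different local dimensions of the spectral measure, which raises the question of which energies carry the measure. For the period-doubling Hamiltonian they proved $\dim_H\Sigma\ge\log\frac{1+\sqrt5}{2}/\log4$ \cite{LQY2}.

Our main results are the following.

\begin{theo}\label{main}
Consider the Thue--Morse Hamiltonian with any $V>0$.

(i) The density of states $\NN$ is exact-dimensional with dimension $1$. More precisely, for $\NN$-a.e. $E$,
\begin{equation}\label{gauge}
\NN([E-r,E+r])\le r\exp\big((\log(1/r))^{1/2+o(1)}\big)\qquad(r\to0).
\end{equation}

(ii) For $\nu$-a.e. $\omega$, the measure $\mu_\omega$ is exact-dimensional with dimension $1$.

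(iii) If $\omega_1\omega_2\cdots=\lim_n\zeta^n(a)$, then $\mu_\omega$ is carried by a set of Hausdorff dimension $0$. The same conclusion holds for all $\omega$ in a dense $G_\delta$ subset of $\Omega$.
\end{theo}

\begin{theo}\label{sc}
For every $V>0$ and every $\omega\in\Omega$, the Thue--Morse Hamiltonian $H_\omega$ has purely singular continuous spectrum.
\end{theo}

\begin{theo}\label{pd}
For every $V>0$, the spectrum of the period-doubling Hamiltonian has Hausdorff dimension $1$.
\end{theo}

For $p>0$ define the time-averaged moments
$$
\langle|X|^p\rangle_\omega(T)=\frac2T\int_0^\infty e^{-2s/T}\sum_{k\in\Z}|k|^p\,|\langle\delta_k,e^{-isH_\omega}\delta_0\rangle|^2\,ds.
$$

\begin{theo}\label{transport}
In both models, for all $V>0$, $\omega\in\Omega$ and $p>0$,
$$
\lim_{T\to\infty}\frac{\log\langle|X|^p\rangle_\omega(T)}{p\log T}=1.
$$
\end{theo}

\begin{rem}{\rm
1) Theorem \ref{main}(i) says that every set of positive $\NN$-measure has Hausdorff dimension one. In particular $\dim_H\Sigma=1$ for the Thue--Morse Hamiltonian. In view of \cite{LL}, we claim no novelty for this corollary.

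2) The picture is the opposite of the Fibonacci one. The dimensions do not depend on the coupling, and there is no drop of dimension from the spectrum to the density of states.

3) By Theorem \ref{main}(iii), ``almost every'' cannot be replaced by ``every'' in (ii). The proof shows that the spectral measure of the Thue--Morse sequence lives on energies with unbounded trace orbits, whose existence was discovered in \cite{LQY1}.

4) Damanik and Tcheremchantsev \cite{DT} obtained the lower bounds $T^{p-1}$ (Thue--Morse) and $T^{(p-5)/2}$ (period-doubling) for the moments, by using single special energies. Theorem \ref{transport} gives the exact exponent for every $p>0$.

5) We do not determine the dimension of the density of states of the period-doubling Hamiltonian.
}\end{rem}

Let us compare our problem with the Sturm case and describe the new ideas. In \cite{LQW}, the trace of the commutator of two consecutive transfer matrices does not depend on the level. Every level thus sees the same coupling, which is the source of the uniform estimates on the bands. In our models the coupling seen at level $n$ changes with $n$. If $t_n$ is the trace at level $n$, this coupling is measured by
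$$
D_n=t_n^2-2-t_{n+1},
$$
the defect in the Chebyshev recursion of a periodic operator. On the spectrum, $D_n$ can be arbitrarily small and it can also grow doubly exponentially.

We first show that under $\NN$ the signs of the $t_n$ are independent fair coin tosses. In the Thue--Morse case, as long as $D_n$ is small, $\log D_n$ follows a centred random walk driven by these signs. A long run of plus signs makes $D_n$ very small, whatever happened before. We read the walk backwards in time and look for such a run at one of its records. This shows that $D_k$ fails to be small at only $n^{1/2+o(1)}$ of the first $n$ levels. So, seen from a typical energy, the operator is nearly periodic at almost all scales.

Theorem \ref{sc} comes from a symmetry. At a fixed energy, exchanging the letters $a$ and $b$ acts on the transfer matrices of all levels $n\ge1$ as conjugation by a single matrix. This turns the Thue--Morse cocycle into a cocycle over the period-doubling subshift. That subshift does have the repetitions needed for Gordon's argument, and we conclude as Damanik does in \cite{D01}.

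The paper is organized as follows. Section \ref{structure} describes the structure of the spectrum and gives the coding. In Section \ref{prepare} we state the two main estimates on transfer matrices. From them we deduce Theorem \ref{main}(i),(ii) and Theorems \ref{pd} and \ref{transport} in Section \ref{formulas}. Section \ref{type} proves Theorem \ref{sc} and Theorem \ref{main}(iii). The two estimates are proved in Sections \ref{walk} and \ref{pdsec}.

\section{The structure and coding of the spectrum}\label{structure}

For a letter $x$ and a word $w=w_1\cdots w_k$ put
$$
M(x,E)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad M(w,E)=M(w_k,E)\cdots M(w_1,E).
$$
We call $\zeta^n(a)$ and $\zeta^n(b)$ the \emph{blocks of level $n$}, and write $A_n$ and $B_n$ for their matrices. For $n\ge1$ let
\begin{equation}\label{defD}
t_n=\tr A_n,\qquad D_n=t_n^2-2-t_{n+1}.
\end{equation}
Then $t_n$ is a monic polynomial in $E$ of degree $2^n$. Scalars are identified with scalar matrices.

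\subsection{The recursions}

In the \emph{Thue--Morse} case, $A_{n+1}=B_nA_n$ and $B_{n+1}=A_nB_n$. So for $n\ge1$ we have $\tr B_n=t_n$, and we can write
$$
A_n=\frac{t_n}2+P_n+Q_n,\qquad B_n=\frac{t_n}2+P_n-Q_n
$$
with $P_n,Q_n$ traceless. The square of a traceless $2\times2$ matrix is minus its determinant. Hence $\det A_n=\det B_n=1$ gives
$$
P_nQ_n=-Q_nP_n,\qquad P_n^2+Q_n^2=t_n^2/4-1.
$$
Multiplying out $B_nA_n$ and $A_nB_n$, we get
\begin{equation}\label{PQ}
t_{n+1}=2+4P_n^2,\qquad P_{n+1}=t_nP_n,\qquad Q_{n+1}=2P_nQ_n.
\end{equation}
Put $Y_n=2-t_{n+1}$. Then $4P_n^2=-Y_n$ and $4Q_n^2=D_n$, so
\begin{equation}\label{TM}
Y_{n+1}=t_n^2Y_n,\qquad D_{n+1}=Y_nD_n,\qquad t_n^2+Y_n=4+D_n.
\end{equation}
This is the classical trace map (see \cite{AP,B}; related matrix formulas are used in \cite{LQY1}). The initial values are
$$
t_1=E^2-V^2-2,\qquad Y_1=4E^2-(E^2-V^2)^2,\qquad D_1=4V^2.
$$

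In the \emph{period-doubling} case, $A_{n+1}=B_nA_n$ and $B_{n+1}=A_n^2$. Hence $B_{n+1}A_{n+1}^{-1}=(B_nA_n^{-1})^{-1}$, and
\begin{equation}\label{unip}
B_nA_n^{-1}=\begin{pmatrix}1&(-1)^n2V\\0&1\end{pmatrix}.
\end{equation}
Put $t_0=E-V$, $y_n=\tr B_n$ and $D_{-1}=2V$. For $n\ge0$ we get, as in \cite{BBG},
\begin{equation}\label{PD}
t_{n+1}=t_ny_n-2,\qquad y_{n+1}=t_n^2-2,\qquad D_n=y_{n+1}-t_{n+1}=-t_nD_{n-1}.
\end{equation}

\begin{lem}\label{basic}
Let $E\in\Sigma$ and $n\ge1$. In both models:

(a) $\min(|t_n|,|t_{n+1}|)\le2$;

(b) $|t_{n+1}|\le2+|D_n|$ and $|D_{n+1}|\le(4+|D_n|)|D_n|$.

\noindent In the Thue--Morse case, moreover,

(c) $Y_n\ge0$ and $D_n\ge0$. In particular $t_{n+1}\le2$.
\end{lem}

\begin{proof}
Part (a) is well known. By \eqref{TM} or \eqref{PD}, on the open set $U=\{|t_n|>2,\ |t_{n+1}|>2\}$ we have $|t_m|>2$ for all $m\ge n$. So $U$ misses the spectra of the periodic operators with period words $\zeta^m(a)$, $m\ge n$. Along even $m$ these converge strongly to some $H_\omega$ with $\omega\in\Omega$. Hence $U\cap\Sigma=\emptyset$.

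If $|t_{n+1}|>2$, then $|t_n|\le2$, and \eqref{defD} gives the first bound in (b). The second follows from the first and the recursions.

If $Y_1<0$, then $t_2>2$ and $t_1^2=4+D_1-Y_1>4$, contrary to (a). Now (c) follows from \eqref{TM}.
\end{proof}

The next lemma is the symmetry mentioned in the introduction.

\begin{lem}\label{symm}
In the Thue--Morse case, assume $Y_1(E)>0$ and put $J=2P_1/\sqrt{Y_1}$. Then $\det J=1$, $J^2=-1$, and
$$
JA_nJ^{-1}=B_n,\qquad JB_nJ^{-1}=A_n\qquad(n\ge1).
$$
In the norm $|u|_E^2=|u|^2+|Ju|^2$ on $\R^2$ we have
\begin{equation}\label{norm}
\|A_n\|_E,\ \|B_n\|_E\le1+\sqrt{D_n}\qquad(n\ge1).
\end{equation}
\end{lem}

\begin{proof}
$J$ is traceless and $J^2=-1$. By \eqref{PQ}, it commutes with every $P_n$ and anticommutes with every $Q_n$. This gives the conjugation formulas.

In the norm $|\cdot|_E$ the matrix $J$ is a rotation by a right angle. So $t_n/2+P_n$ is a multiple of a rotation, with norm $\sqrt{(t_n^2+Y_n)/4}=\sqrt{1+D_n/4}$. The matrix $Q_n$ is a multiple of a reflection, with norm $\sqrt{D_n}/2$. Adding the two norms gives \eqref{norm}.
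\end{proof}

\subsection{The coding}

Write $N(E)=\NN((-\infty,E])$. Let $\Sigma'$ be the set of $E\in\Sigma$ for which $N(E)$ is not a dyadic rational. It has full $\NN$-measure. For $n\ge1$ define
$$
\tau_n=2\cos(2^n\pi N(E)),\qquad\text{so that}\qquad\tau_{n+1}=\tau_n^2-2.
$$
In the Thue--Morse case we set $t_0(E)=E$, for use in the next lemma only. Let $\ep_n=\sgn t_n$. For the period-doubling model, a related coding appears in \cite{LQY2}.

\begin{lem}\label{coding}
In both models, the zeros of $t_0t_1\cdots t_n$ cut $\R$ into $2^{n+1}$ intervals, each of $\NN$-measure $2^{-n-1}$. These intervals correspond bijectively to the values of $(\ep_0,\dots,\ep_n)$. In particular, under $\NN$ the signs $\ep_n$ are independent and uniform on $\{\pm1\}$. On $\Sigma'$ no $t_n$ vanishes, and
\begin{equation}\label{radical}
\tau_n=\ep_n\sqrt{2+\tau_{n+1}},\qquad t_n=\ep_n\sqrt{2+t_{n+1}+D_n}\qquad(n\ge1).
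\end{equation}
\end{lem}

\begin{proof}
We first check that at a real zero of $t_n$, $n\ge0$,
\begin{equation}\label{atzero}
t_{n+1}<0\qquad\text{and}\qquad t_m>0\quad(m\ge n+2).
\end{equation}
In the period-doubling case, \eqref{PD} gives $t_{n+1}=-2$ and $t_m=2$.

In the Thue--Morse case, $Y_1<0$ implies $|t_1|>2$ and $t_m>2$ for all $m\ge2$. At $E=0$ we have $Y_1=-V^4$ and $t_1<0$, which settles $n=0$. At a zero of $t_n$ with $n\ge1$ we must have $Y_1\ge0$. Then $t_{n+1}=-2-D_n\le-2$. Also $Y_{n+1}=0$, so $t_m=2$ for $m\ge n+2$.

Suppose inductively that $t_0\cdots t_n$ has $2^{n+1}-1$ distinct real zeros, and that each complementary interval has exactly one endpoint which is a zero of $t_n$. By \eqref{atzero}, $t_{n+1}$ is negative at this endpoint. It is positive at the other one, which may be $\pm\infty$. Since $\deg t_{n+1}=2^{n+1}$, it has exactly one zero, a simple one, in each interval. This continues the induction and gives the bijection with the signs.

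It follows that for $m>n$ each of the $2^{n+1}$ intervals contains $2^{m-n-1}$ zeros of $t_m$. The zeros of $t_m$ are the eigenvalues of the restriction of the operator to a block $\zeta^m(a)$, with a Floquet boundary condition. So their normalized counting measures converge weakly to $\NN$. As $\NN$ has no atoms, each interval has measure $2^{-n-1}$.

In particular, $N$ takes the values $(j-\frac12)2^{-n}$, $1\le j\le2^n$, at the zeros of $t_n$. Hence $\sgn t_n=\sgn\tau_n$ on $\Sigma'$ for $n\ge1$, and \eqref{radical} follows.
\end{proof}

\begin{lem}\label{shadow}
There is an absolute constant $C_0$ such that, in both models, if $E\in\Sigma'$, $k\ge2$ and $|D_{k-1}|\le1$, then
$$
|t_k-\tau_k|\le C_0|D_{k-1}|^{1/4}.
$$
\end{lem}

\begin{proof}
On $[-2,2]$ consider the distance $d(x,y)=|\arccos(x/2)-\arccos(y/2)|$. It satisfies
$$
\tfrac12|x-y|\le d(x,y)\le\tfrac\pi2\sqrt{|x-y|},
$$
and both maps $x\mapsto\pm\sqrt{2+x}$ divide it by $2$.

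Let $\bar t_j$ and $x_j$ be the points of $[-2,2]$ nearest to $t_j$ and to $t_j^2-2$. Then $\bar t_j=\ep_j\sqrt{2+x_j}$ and $|x_j-\bar t_{j+1}|\le|D_j|$. With $m_j=\min(|D_j|,1)$, \eqref{radical} gives
$$
d(\bar t_j,\tau_j)=\tfrac12d(x_j,\tau_{j+1})\le\tfrac12d(\bar t_{j+1},\tau_{j+1})+\tfrac\pi2m_j^{1/4}.
$$
By Lemma \ref{basic}(b), $m_{j+1}\le5m_j$. Iterating,
$$
d(\bar t_k,\tau_k)\le\frac\pi2\sum_{i\ge0}2^{-i}5^{(i+1)/4}|D_{k-1}|^{1/4},
$$
and the series converges. Finally, $|t_k-\bar t_k|\le|D_{k-1}|$ by Lemma \ref{basic}(b).
\end{proof}

The same contraction shows that $\tau_n$ is a function of $(\ep_j)_{j\ge n}$.

\section{Growth of transfer matrices}\label{prepare}

For $\ell\ge1$, let $\Lambda_E(\ell)\ge1$ be the maximum of $\|M(w,E)\|$ over all words $w$ of length at most $\ell$ which occur in $\Omega$. The next two theorems are the main estimates of the paper.

\begin{theo}[Thue--Morse]\label{growthTM}
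For $\NN$-a.e. $E$,
$$
\log\Lambda_E(\ell)\le(\log\ell)^{1/2+o(1)}\qquad(\ell\to\infty).
$$
\end{theo}

\begin{theo}[Period-doubling]\label{growthPD}
For every $\delta>0$ there is a set $S\subset\Sigma$ such that $\dim_HN(S)\ge1-\delta$, and $\sup_\ell\ell^{-\delta}\Lambda_E(\ell)<\infty$ for all $E\in S$.
\end{theo}

They are proved in Sections \ref{walk} and \ref{pdsec}. We also need two standard facts.

\begin{lem}\label{blocks}
A word of length at most $2^n$ which occurs in $\Omega$ is a concatenation of blocks of levels at most $n$. Their levels form a strictly increasing sequence followed by a strictly decreasing one.
\end{lem}

\begin{proof}
The word occurs in some $\zeta^m(a)$. Decompose the interval it occupies into maximal dyadic intervals.
\end{proof}

\begin{lem}\label{green}
Let $E\in\R$, $0<r<1$ and $\Lambda\ge\Lambda_E(1/r)$. Put $L=\lfloor1/(r\Lambda)\rfloor$.

(a) If $z\in\mathbb C$, $|z-E|\le2r$, and $w$ is a word of length at most $L$ occurring in $\Omega$, then $\|M(w,z)^{\pm1}\|\le e^2\Lambda$.

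(b) For every $\omega\in\Omega$ we have $\mu_\omega([E-r,E+r])\le4e^4r\Lambda^3$. The same bound holds for $\NN$.
\end{lem}

\begin{proof}
Expanding the product in powers of $z-E$ gives $\|M(w,z)\|\le\Lambda(1+2r\Lambda)^L$. The inverse has the same norm, so (a) follows.

Let $\psi=(H_\omega-E-ir)^{-1}\delta_0$. By (a), $|(\psi_{k+1},\psi_k)|\ge|\psi_0|/(e^2\Lambda)$ for $0\le k\le L$. Hence
$$
|\psi_0|\ge\operatorname{Im}\psi_0=r\|\psi\|^2\ge\frac{r(L+1)|\psi_0|^2}{2e^4\Lambda^2}\ge\frac{|\psi_0|^2}{2e^4\Lambda^3}.
$$
So the spectral measure of $\delta_0$ gives $[E-r,E+r]$ mass at most $2r\operatorname{Im}\psi_0\le4e^4r\Lambda^3$. Shifting $\omega$ gives the same bound for $\delta_1$. Integrating over $\omega$ gives it for $\NN$.
\end{proof}

\section{Dimension formulas and transport}\label{formulas}

\noindent{\bf Proof of Theorem \ref{main}(i) and (ii).}
Let $S$ be the Borel set of energies for which the bound of Theorem \ref{growthTM} holds. By Lemma \ref{green}(b), the estimate \eqref{gauge} holds at every $E\in S$, both for $\NN$ and for every $\mu_\omega$. So all these measures have lower local dimension at least $1$ on $S$.

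We have $\NN(S)=1$, and therefore $\mu_\omega(S)=1$ for $\nu$-a.e. $\omega$. Any finite measure on $\R$ has upper local dimension at most $1$ almost everywhere. This proves both statements. \hfill$\Box$

\medskip

The following lemma contains Theorem \ref{pd}.

\begin{lem}\label{large}
In both models, for every $\epsilon\in(0,1)$ there are $S_\epsilon\subset\Sigma$ and $C_\epsilon$ such that $\dim_HS_\epsilon>1-\epsilon$, and $\Lambda_E(\ell)\le C_\epsilon\ell^\epsilon$ for all $E\in S_\epsilon$ and $\ell\ge1$.
\end{lem}

\begin{proof}
Let $\delta=\epsilon/10$ and take $S$ as in Theorem \ref{growthPD}. In the Thue--Morse case, the set $S$ of the previous proof has the same two properties, because $N(S)$ has full Lebesgue measure in $[0,1]$.

The set $S$ is the countable union of the sets
$$
S^{(j)}=\{E\in S:\Lambda_E(\ell)\le j\ell^\delta\text{ for all }\ell\ge1\}.
$$
So $\dim_HN(S^{(j)})\ge1-2\delta$ for some $j$. By Lemma \ref{green}(b), $N$ is H\"older continuous on $S^{(j)}$ with exponent $1-3\delta$. Hence $\dim_HS^{(j)}\ge(1-3\delta)(1-2\delta)>1-\epsilon$.
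\end{proof}

\noindent{\bf Proof of Theorem \ref{transport}.}
The ballistic upper bound $\langle|X|^p\rangle_\omega(T)\le C_pT^p$ for $T\ge1$ holds for every bounded potential. For the lower bound we use the method of \cite{DT}. By Parseval's formula,
$$
\langle|X|^p\rangle_\omega(T)=\frac1{\pi T}\int_\R\sum_k|k|^p|\psi_k(x)|^2\,dx,\qquad\psi(x)=(H_\omega-x-i/T)^{-1}\delta_0.
$$
Apply Lemma \ref{green}(a) with $r=1/T$ and $\Lambda=C_\epsilon T^\epsilon$, so that $L\ge cT^{1-\epsilon}$ for large $T$. Here and below, $c>0$ does not depend on $T$.

Let $x$ lie within $1/T$ of $S_\epsilon$. The equation for $\psi$ at the site $0$ shows that one of the vectors $(\psi_1,\psi_0)$ and $(\psi_0,\psi_{-1})$ has norm at least $c$. Propagating this vector for $L$ steps away from $0$, we get
$$
\sum_k|k|^p|\psi_k(x)|^2\ge cL^{p+1}\Lambda^{-2}.
$$
The lower box dimension of $S_\epsilon$ exceeds $1-\epsilon$. So for large $T$, the set of such $x$ has Lebesgue measure at least $T^{-\epsilon}$. Therefore $\langle|X|^p\rangle_\omega(T)\ge cT^{p-(p+4)\epsilon}$. As $\epsilon$ is arbitrary, the theorem follows. \hfill$\Box$

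\section{Proof of Theorem \ref{sc} and Theorem \ref{main}(iii)}\label{type}

In this section we consider the Thue--Morse case. Since $\Sigma$ has zero Lebesgue measure \cite{BG}, every $\mu_\omega$ is singular.

\subsection{Absence of eigenvalues}

Let $E\in\Sigma$, and let $\psi$ be a solution of $H_\omega\psi=E\psi$ which tends to $0$ at $\pm\infty$. We show that $\psi=0$. By Lemma \ref{basic}(c), $Y_1\ge0$.

\smallskip
\noindent{\bf Case 1:} $Y_1=0$. Then $P_1^2=0$. By \eqref{PQ}, the matrices $A_2-1$ and $B_2-1$ are equal to
$$
P_1(t_1\pm2Q_1)=(t_1\mp2Q_1)P_1.
$$
Cut $\omega$ into blocks of level $2$, and let $\Psi_j$ be the vectors $(\psi_{k+1},\psi_k)^t$ at the successive cuts. The first expression shows that $P_1\Psi_j$ does not depend on $j$, so it is $0$. The second then shows that $\Psi_j$ does not depend on $j$. Hence $\psi=0$.

\smallskip
\noindent{\bf Case 2:} $Y_1>0$. Let $J$ be as in Lemma \ref{symm}. Cut $\omega$ into blocks of level $1$. Put $x_j=0$ if the $j$-th block is $\zeta(a)$, and $x_j=1$ if it is $\zeta(b)$. Let $\Psi_j$ be the solution vector entering the $j$-th block, and let $\Phi_j=J^{-x_j}\Psi_j$. Since $\Psi_{j+1}=J^{x_j}A_1J^{-x_j}\Psi_j$ and $J^{-1}=-J$, we have
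\begin{equation}\label{twist}
\Phi_{j+1}=\pm J^{p_j}A_1\Phi_j,\qquad p_j=|x_{j+1}-x_j|.
\end{equation}
Moreover $\Phi_j\to0$ as $|j|\to\infty$.

Let $\xi$ be the period-doubling substitution, written as $\xi(1)=10$, $\xi(0)=11$. If a sequence is the Thue--Morse image of $x'$, then its difference sequence is the $\xi$-image of the difference sequence of $x'$. So $p=(p_j)$ has nested decompositions into the words $\xi^n(0)$ and $\xi^n(1)$, $n\ge0$. At level $n$ write
$$
p=\cdots\xi^n(e_{-1})\,\xi^n(e_0)\,\xi^n(e_1)\cdots,
$$
where $\xi^n(e_0)$ covers the index $0$. The sequence $(e_i)$ is a concatenation of the words $10$ and $11$. So all its zeros have indices of the same parity.

By Lemma \ref{symm} we have $A_nJA_n=JA_{n+1}$ and $(JA_n)^2=-A_{n+1}$. By induction, the product of the matrices in \eqref{twist} over $\xi^n(1)$ is $\pm JA_{n+1}$, and over $\xi^n(0)$ it is $\pm A_{n+1}$.

Let $q=2^n$. The words $\xi^n(0)$ and $\xi^n(1)$ differ only in their last letter. So $p_{iq}\cdots p_{(i+1)q-1}$ is a cyclic permutation of $\xi^n(e_i)$, by an amount independent of $i$. Hence there is $G_n\in{\rm SL}(2,\R)$, conjugate to $JA_{n+1}$, such that
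$$
\Phi_{(i+1)q}=\pm G_n\Phi_{iq}\qquad\text{whenever }e_i=1.
$$
Its trace $g_n$ satisfies $g_n^2=2-t_{n+2}$. By Lemma \ref{basic}(a), $|g_n|\le2$ for infinitely many $n$. The Cayley--Hamilton theorem gives
\begin{equation}\label{CH}
\Phi_0=g_nG_n^{\pm1}\Phi_0-G_n^{\pm2}\Phi_0,\qquad g_n\Phi_0=G_n\Phi_0+G_n^{-1}\Phi_0.
\end{equation}

\smallskip
\noindent{\bf Claim:} For infinitely many $n$,
\begin{equation}\label{gordon}
\max\{|\Phi_{i2^n}|:i=\pm1,\pm2\}\ge|\Phi_0|/3.
\end{equation}

\noindent$\lhd$ By the parity restriction, the word $e_{-2}e_{-1}e_0e_1$ at level $n$ is of one of three kinds.

(A) It is $1111$, $0111$ or $1110$. These are exactly the cases with $e_{-1}e_0=11$. Then \eqref{gordon} holds, by the first identity in \eqref{CH} if $|g_n|\le2$, and by the second if $|g_n|>2$.

(B) It is $1010$ or $0101$. A zero is always the second letter of $\xi(1)$. So at level $n+1$ we have $e_{-1}e_0=11$, and level $n+1$ is of kind (A).

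(C) It is $1011$ or $1101$. Then \eqref{gordon} holds if $|g_n|\le2$, by the first identity in \eqref{CH}.

Either (A) occurs infinitely often, or (C) occurs for all large $n$. The claim follows in both cases. \hfill$\rhd$

\smallskip
By the claim, $\Phi_0=0$, and so $\psi=0$. This proves Theorem \ref{sc}. \hfill$\Box$

\subsection{The spectral measure of the Thue--Morse sequence}

Assume $\omega_1\omega_2\cdots=\lim_n\zeta^n(a)$. Write $\|\psi\|_L^2=\sum_{k=1}^L|\psi_k|^2$. A nonzero real solution $\psi$ is \emph{subordinate at $+\infty$} if $\|\psi\|_L/\|\varphi\|_L\to0$ for every solution $\varphi$ independent of $\psi$. We use the following part of subordinacy theory (\cite{G}; see \cite{JL,DF} for the discrete case): the singular part of $\mu_\omega$ is carried by the energies which have such a solution.

\begin{prop}\label{nosub}
Let $E\in\Sigma$. If $Y_n>0$ for all $n$ and $\liminf D_n<\infty$, then no solution is subordinate at $+\infty$.
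\end{prop}

\begin{proof}
As long as $Y_n<1$, \eqref{TM} gives $D_{n+1}\le D_n$ and $Y_{n+1}\ge3Y_n$. Hence there is $C_1$ such that $D_n\le C_1$ and $Y_n\ge1$ for infinitely many $n$. We consider only these $n$.

By Lemma \ref{symm}, the pairs $(A_n,B_n)$ lie in a compact set $\mathcal K$ of pairs $(A,B)\in{\rm SL}(2,\R)^2$ for which the traceless part of $A+B$ is $sJ$ with $|s|\ge1$. Since $J$ has no real eigenvector, no pair in $\mathcal K$ has a common invariant line in $\R^2$.

The first eight blocks of level $n$ follow the pattern $abbabaab$. Let $\psi$ be a real solution with unit initial vector $u_0$, and let $u_0,\dots,u_7$ be the vectors entering these blocks. Then
$$
\|\psi\|_{8\cdot2^n}^2=\sum_{i=0,3,5,6}q_a(u_i)+\sum_{i=1,2,4,7}q_b(u_i),
$$
where $q_a$ and $q_b$ are nonnegative quadratic forms depending only on $n$ and $E$.

For any pair in $\mathcal K$, the vectors $u_3$, $u_5=BAu_3$ and $u_6=Au_5$ span $\R^2$. Otherwise their line would be invariant under $A$ and $B$. In the same way $u_1$, $u_2=Bu_1$ and $u_4=ABu_2$ span $\R^2$. By compactness there is $C_2$, independent of $n$ and $u_0$, with
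$$
C_2^{-1}(\tr q_a+\tr q_b)\le\|\psi\|_{8\cdot2^n}^2\le C_2(\tr q_a+\tr q_b).
$$
So all normalized solutions have comparable norms along a sequence of lengths.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(iii).}
By Proposition \ref{nosub}, $\mu_\omega$ is carried by the union of a countable set and
$$
\Sigma_\infty=\{E\in\Sigma:D_n\to\infty\}.
$$
We show that $\dim_H\Sigma_\infty=0$. By \eqref{defD} and Lemma \ref{basic}, for $E\in\Sigma$ and $k\ge2$,
\begin{equation}\label{alternate}
D_k>4\ \Longrightarrow\ \text{one of $t_k,t_{k+1}$ is $<-2$ and the other lies in $[-2,2]$}.
\end{equation}
So for $E\in\Sigma_\infty$ and all large $k$ of one parity, we have $|t_k|\le2$ and $|t_{k+2}|\le2$. For these $k$, \eqref{TM} gives $Y_k\ge D_k$ and $Y_{k+1}\le4$. Hence
$$
t_k^2=Y_{k+1}/Y_k\le4/D_k<1.
$$
Applying this to $k+2$ gives $Y_{k+1}>1$, and so $D_{k+2}=Y_{k+1}Y_kD_k\ge D_k^2$. Thus $D_k$ grows doubly exponentially, and $|t_k(E)|\le e^{-k^2}$ for infinitely many $k$.

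On a band of the periodic operator with period word $\zeta^k(a)$ we have $t_k(E)=2\cos(2^k\kappa)$, where $\kappa$ is the quasi-momentum. The $\kappa$-derivative of the Floquet matrix has norm at most $2$, so $|dE/d\kappa|\le2$. It follows that $|t_k'|\ge1$ wherever $|t_k|\le1$. So $\{|t_k|\le e^{-k^2}\}$ consists of $2^k$ intervals of length at most $2e^{-k^2}$. Since $\sum_k2^ke^{-sk^2}<\infty$ for every $s>0$, we get $\dim_H\Sigma_\infty=0$.

The last assertion is a category argument in the manner of \cite{S}. A probability $\mu$ is carried by a set of dimension zero if and only if, for every $j$, there are finitely many open intervals $I$ with $\sum|I|^{1/j}<2^{-j}$ and $\mu(\bigcup I)>1-2^{-j}$. For each $j$ this is an open condition on $\mu$ in the weak topology, and $\omega\mapsto\mu_\omega$ is weakly continuous. So the phases in question form a $G_\delta$ set. This set is nonempty and shift invariant, hence dense. \hfill$\Box$

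\section{Typical energies of the Thue--Morse Hamiltonian}\label{walk}

We now prove Theorem \ref{growthTM}. We write $\PP$ and $\EE$ for probability and expectation under $\NN$. We work on the full measure set $\Sigma'\cap\{Y_1>0\}$, on which all $D_k$ are positive. Let $\mathscr G_r$ be the $\sigma$-algebra generated by $(\ep_j)_{j\ge r}$. Then $\tau_r$ is $\mathscr G_r$-measurable, $|\tau_r|$ is $\mathscr G_{r+1}$-measurable, and $\ep_r$ is independent of $\mathscr G_{r+1}$. The letter $C$ denotes absolute constants.

By Lemma \ref{blocks} and \eqref{norm},
$$
\log\Lambda_E(2^n)\le O_E(1)+2\sum_{k=1}^n\log(1+\sqrt{D_k}).
$$
So it is enough to prove that almost surely, for all large $n$,
\begin{equation}\label{goal}
\sum_{k=1}^n\log(1+\sqrt{D_k})\le\sqrt n\,e^{C\sqrt{\log n}}.
\end{equation}

\subsection{Two patterns of signs}

\begin{lem}\label{reset}
Let $K\ge2$ and $m\ge K+2$. If $\ep_{m-K}=\cdots=\ep_m=1$, then $D_m\le2^{2K-K^2/2}$.
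\end{lem}

\begin{proof}
The traces $t_{m-K},\dots,t_m$ lie in $(0,2]$. Hence $D_{m-K}\le2$ and $Y_{m-1}\le2$. For $m-K\le i<m$ we have $t_i^2=2+t_{i+1}+D_i\ge2$, so $Y_{i+1}\ge2Y_i$. Therefore
$$
D_m=D_{m-K}\prod_{l=0}^{K-1}Y_{m-1-l}\le2\prod_{l=0}^{K-1}2^{1-l}\le2^{2K-K^2/2}.\qedhere
$$
\end{proof}

For $r\ge1$ and $j\ge0$, consider the signs $\ep_k$ with $r+1\le k\le r+j+1$. Let $\mathcal A_{r,j}$ be the event that those with $k$ even are all negative, or those with $k$ odd are all negative. This event decreases with $j$, and $\mathcal A_{r,0}$ is the whole space. Moreover
\begin{equation}\label{probA}
\mathcal A_{r,j}\in\mathscr G_{r+1},\qquad\PP(\mathcal A_{r,j})\le2\cdot2^{-j/2}.
\end{equation}

\begin{lem}\label{excursion}
Let $r,j\ge1$. If $D_{r+1},\dots,D_{r+j}>4$, then $\mathcal A_{r,j}$ occurs. If in addition $D_r\le4$, then $D_r\ge1/2$ and $\log D_{r+j}\le C2^{j/2}$.
\end{lem}

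\begin{proof}
The first statement follows from \eqref{alternate}. Assume $D_r\le4$. Lemma \ref{basic}(b) gives $D_r\ge1/2$, $D_{r+1}\le32$ and $D_{r+2}\le C$.

Suppose $D_k>4$. Then $D_{k+1}\le2D_k^2$ always, and $D_{k+1}\le4D_k$ if $t_{k+1}\ge-2$. By Lemma \ref{basic}(a), the second bound applies in at least one of any two consecutive steps. So $32D_{k+2}\le(32D_k)^2$ for $r+1\le k\le r+j-2$, and the result follows.
\end{proof}

\subsection{Most levels have small defect}

Fix a large $n$. Let $K$ be the least positive integer with $2^{2K-K^2/2}\le n^{-100}$. Then $K\le C\sqrt{\log n}$. Put
$$
B=11\log n,\qquad R=2^K(\log n)^4,\qquad h_n=R\log n\le e^{C\sqrt{\log n}},
$$
$$
\mathcal R_n=\{2-|\tau_k|\ge n^{-10}\text{ for }1\le k\le n+1\}.
$$
Since $N(E)$ is uniformly distributed on $[0,1]$, we have $\PP(\mathcal R_n^c)\le Cn^{-4}$.

\begin{prop}\label{small}
For $n$ large and $1\le r\le n$, almost surely
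$$
\PP\big(\{D_r>2n^{-100}\}\cap\mathcal R_n\mid\mathscr G_{r+1}\big)\le h_n/\sqrt r.
$$
\end{prop}

\begin{proof}
We may assume $r\ge h_n^2$. In this proof all probabilities and expectations are conditional on $\mathscr G_{r+1}$. Let $T=r-K-2$. Define the backward walk
$$
W_i=\sum_{k=r-i+1}^rf_k,\qquad f_k=\log(2-\tau_k),\qquad0\le i\le T.
$$
It is adapted to the filtration $\mathscr F_i=\mathscr G_{r+1-i}$. Call $i\in[0,T]$ a \emph{record} if $W_i\le W_j$ for all $j\le i$. Call a record $i$ \emph{successful} if $\ep_{r-i-K}=\cdots=\ep_{r-i}=1$.

\smallskip
\noindent{\bf Claim 1:} On $\mathcal R_n$, if there is a successful record, then $D_r\le2n^{-100}$.

\noindent$\lhd$ Let $i$ be a successful record and let $m=r-i$. By Lemma \ref{reset}, $D_m\le n^{-100}$. Let $m<k\le r$ and assume $D_m,\dots,D_{k-1}\le2n^{-100}$. For $m<j\le k$, Lemma \ref{shadow} gives $|t_j-\tau_j|\le Cn^{-25}$. Hence $2-t_j\le(2-\tau_j)(1+Cn^{-15})$ on $\mathcal R_n$. Since $i$ is a record,
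$$
D_k=D_m\prod_{j=m+1}^k(2-t_j)\le n^{-100}e^{W_i-W_{r-k}}(1+Cn^{-15})^n\le2n^{-100}.
$$
The claim follows by induction. \hfill$\rhd$

\smallskip
We next compare $W_i$ with a martingale. From $2-\tau_{k+1}=(2-\tau_k)(2+\tau_k)$ we get
$$
2f_k-f_{k+1}=-\ep_k\gamma_k,\qquad\gamma_k=\log\frac{2+|\tau_k|}{2-|\tau_k|},
$$
and $\gamma_k$ is $\mathscr G_{k+1}$-measurable. So
$$
M_i=-\sum_{k=r-i+1}^r\ep_k\min(\gamma_k,B)
$$
is an $\mathscr F_i$-martingale with increments bounded by $B$. On $\mathcal R_n$ we have $|f_k|\le B$ and $\gamma_k\le B$ for $k\le n+1$. Therefore
\begin{equation}\label{WM}
|W_i-M_i|=|f_{r+1}-f_{r-i+1}|\le2B\qquad\text{on }\mathcal R_n.
\end{equation}
If $|\tau_{k+1}|\le1$, then $|\tau_k|\ge1$. So of any two consecutive increments of $M$, at least one has modulus at least $\log3>1$.

\smallskip
\noindent{\bf Claim 2:} $\PP(M_i>-R\text{ for all }i\le T)\le CR/\sqrt r$.

\noindent$\lhd$ Let $\rho$ be the first $i$ such that $M_i\le-R$, or $M_i\ge\sqrt T$, or $i=T$. Let $Z=M_\rho+R+B$. Since $r\ge h_n^2$, we have $0\le Z\le2\sqrt T$. By optional stopping, $\EE Z=R+B\le2R$. Hence $\PP(M_\rho\ge\sqrt T)\le2R/\sqrt T$.

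The squares of the first $\rho$ increments add up to at least $(\rho-1)/2$. Thus
$$
\tfrac12\EE(\rho-1)\le\EE M_\rho^2\le\EE Z^2\le4R\sqrt T,
$$
and $\PP(\rho=T)\le CR/\sqrt T$. Adding the two bounds proves the claim. \hfill$\rhd$

\smallskip
Let $i_1=0$, and let $i_{l+1}$ be the first record which is at least $i_l+K+1$, if there is one. These are stopping times. The success of $i_l$ depends on the next $K+1$ signs to be revealed. So it has probability $2^{-K-1}$ given $\mathscr F_{i_l}$, and it is decided by time $i_{l+1}$. Put $l_0=\lceil2^{K+1}\log n\rceil$. Then
\begin{equation}\label{trials}
\PP(i_1,\dots,i_{l_0}\text{ exist and none is successful})\le(1-2^{-K-1})^{l_0}\le1/n.
\end{equation}

Suppose that $\mathcal R_n$ occurs and $M_i\le-R$ for some $i\le T$. By \eqref{WM}, $\min_iW_i\le-R+2B$. Each step lowers the minimum of $W$ by at most $B$, so there are at least $R/B-2$ records. For large $n$ this number exceeds $(K+1)l_0$, so $i_1,\dots,i_{l_0}$ exist.

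By Claims 1 and 2 and \eqref{trials}, the probability in the proposition is at most $CR/\sqrt r+1/n\le h_n/\sqrt r$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{growthTM}.}
By Lemma \ref{excursion} and \eqref{probA}, almost surely there is $k_0$ with $D_{k_0}\le4$. For $k_0\le k\le n$, let $r\le k$ be the last index with $D_r\le4$, and let $j=k-r$. Then
$$
\log(1+\sqrt{D_k})\le2n^{-50}+C2^{j/2}\,\mathbf 1_{\{D_r>2n^{-100}\}}\mathbf 1_{\mathcal A_{r,j}}.
$$
This is clear for $j=0$, and it follows from Lemma \ref{excursion} for $j\ge1$.

Let $j_n=\lceil10\log_2n\rceil$. By \eqref{probA}, the event $\bigcup_{r\le n}\mathcal A_{r,j_n}$ has probability at most $2n^{-4}$. Outside this event and $\mathcal R_n^c$,
$$
\sum_{k=k_0}^n\log(1+\sqrt{D_k})\le1+CX_n,
$$
where
$$
X_n=\sum_{r=1}^n\sum_{j=0}^{j_n}2^{j/2}\,\mathbf 1_{\{D_r>2n^{-100}\}\cap\mathcal R_n}\mathbf 1_{\mathcal A_{r,j}}.
$$
We condition each term on $\mathscr G_{r+1}$. Proposition \ref{small} and \eqref{probA} give
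$$
\EE X_n\le\sum_{r=1}^n\frac{h_n}{\sqrt r}\cdot2(j_n+1)\le C\sqrt n\,h_n\log n.
$$
So $\PP(X_n>\sqrt n\,h_n(\log n)^3)\le C(\log n)^{-2}$. All the exceptional probabilities are summable along $n=2^i$. By the Borel--Cantelli lemma, \eqref{goal} holds almost surely for all large $n$ of this form. Its left side increases with $n$, so after enlarging $C$ it holds for all large $n$. \hfill$\Box$

\section{The period-doubling Hamiltonian}\label{pdsec}

We prove Theorem \ref{growthPD}. Here the product of the model multipliers $\tau_j$ telescopes, so there is no random walk to exploit. Instead we prescribe a small proportion of the signs. The letters $c,C$ denote positive absolute constants.

Fix a large integer $K$ and let $L=\lfloor K/100\rfloor$. Cut the positive integers into consecutive segments of length $K^3$. For a segment $[k,k')$, put $m=k+K$ and impose the following conditions:
\begin{itemize}
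\item[(P1)] $\ep_k$ is such that $D_k<0$;
\item[(P2)] $\ep_{k+1}=-1$ and $\ep_{k+2}=\cdots=\ep_m=1$;
\item[(P3)] $\ep_j=-1$ for those $j\in\{m+1,\ m+1+L,\ m+1+2L,\dots\}$ with $j<k'$.
\end{itemize}
By \eqref{PD}, $\sgn D_k=(-1)^{k+1}\ep_0\cdots\ep_k$. So (P1) determines $\ep_k$ from the earlier signs. Let $S$ be the set of $E\in\Sigma'$ which satisfy (P1)--(P3) in every segment.

By Lemma \ref{coding}, an admissible sequence of signs determines nested dyadic intervals, and hence a point $\theta\in[0,1]$. The sequence has infinitely many minus signs, so $\theta$ is not dyadic. Thus $\theta=N(E)$ for some $E\in S$. The proportion of prescribed signs is at most $C/K$. Choosing the other signs at random gives a measure on $N(S)$ under which a dyadic interval of length $2^{-n}$ has mass $O_K(2^{-(1-C/K)n})$. By the mass distribution principle,
\begin{equation}\label{dimS}
\dim_HN(S)\ge1-C/K.
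\end{equation}

\begin{lem}\label{pdorbit}
Let $K$ be large and $E\in S$. In every segment, $|D_j|\le2^{-K/2}$ for $k\le j<k'$, and
$$
4-t_j^2\ge\begin{cases}c4^{-K},&k\le j\le m,\\ c4^{-L},&m<j<k'.\end{cases}
$$
\end{lem}

\begin{proof}
\emph{The range $k\le j\le m$.} By (P1), (P2) and \eqref{PD},
$$
-2<y_{k+1}<t_{k+1}<0.
$$
For $k+1\le j<m$ we have $t_jy_j=t_{j+1}+2>2$. Induction with \eqref{PD} shows that $1<|t_j|,|y_j|<2$ for these $j$, and that $t_j,y_j$ are positive when $j\ge k+2$.

Put $(\alpha_j,\beta_j)=(2+t_j,2+y_j)$ for $j=k+1$, and $(\alpha_j,\beta_j)=(2-t_j,2-y_j)$ for $k+2\le j\le m$. Then for $k+1\le j<m$ we have $\alpha_j,\beta_j\in(0,1)$ and
$$
\alpha_{j+1}=2\alpha_j+2\beta_j-\alpha_j\beta_j,\qquad\beta_{j+1}=4\alpha_j-\alpha_j^2.
$$
Let $u_j=2\alpha_j+\beta_j$. Then $u_{j+1}=4u_j-\alpha_j^2-2\alpha_j\beta_j$, and so
$$
3u_j\le u_{j+1}\le4u_j,\qquad\alpha_{j+1}\ge u_j.
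$$
Since $u_{m-1}<3$, we get $|D_k|=\alpha_{k+1}-\beta_{k+1}\le u_{k+1}\le3^{3-K}$. As $|t_j|<2$ throughout this range,
\begin{equation}\label{pdreset}
|D_j|\le27(2/3)^K\qquad(k\le j\le m).
\end{equation}
Next, $\ep_{m+1}=-1$ means $t_my_m<2$, which forces $u_m>1/2$. Hence $u_j\ge4^{-K}$ and $\alpha_j\ge4^{-K}/3$ for $k+1\le j\le m$. Also $t_k^2=\beta_{k+1}<1$. This gives the lower bound for $4-t_j^2$.

\emph{The range $m<j<k'$.} For $m+2\le i\le k'+1$, one of $\ep_i,\dots,\ep_{i+L}$ is negative. By \eqref{radical}, $\arccos(\tau_i/2)\ge2^{-L-1}\pi$, so $2-\tau_i\ge c4^{-L}$. Now
$$
4-\tau_j^2=2-\tau_{j+1},\qquad\tau_j^2(4-\tau_j^2)=2-\tau_{j+2}.
$$
So for $m<j<k'$ we have $4-\tau_j^2\ge c4^{-L}$ and $|\tau_j|\ge c2^{-L}$. Moreover
$$
\prod_{i=m+1}^j\tau_i^2=\frac{4-\tau_{j+1}^2}{4-\tau_{m+1}^2}\le C4^L.
$$
Assume $|D_m|,\dots,|D_{j-1}|\le2^{-K/2}$. Lemma \ref{shadow} gives $|t_i-\tau_i|\le C2^{-K/8}$ for $m<i\le j$. By \eqref{pdreset}, for large $K$,
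$$
|D_j|=|D_m|\prod_{i=m+1}^j|t_i|\le C(2/3)^K\,2^L\big(1+C2^{L-K/8}\big)^{K^3}\le2^{-K/2}.
$$
This completes the induction. Since $2^{-K/8}=o(4^{-L})$, we also get $4-t_j^2\ge c4^{-L}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{growthPD}.}
Let $E\in S$. By Lemma \ref{pdorbit}, every $A_j$ with $j\ge1$ is elliptic. Let $|\cdot|_j$ be the Euclidean norm on $\R^2$, given by a quadratic form of determinant one, in which $A_j$ is a rotation. Put $s_j=\sqrt{4-t_j^2}$.

By \eqref{unip}, $B_j=(1+Z_j)A_j$ with $Z_j$ nilpotent. In an orthonormal basis for $|\cdot|_j$ we compute
$$
|D_{j-1}|=|\tr(Z_jA_j)|=\tfrac12s_j\|Z_j\|_j.
$$
Since $A_{j+1}=B_jA_j$, it follows that
\begin{equation}\label{pdnorm}
\|B_j\|_j=\|A_{j+1}\|_j\le1+2|D_{j-1}|/s_j.
\end{equation}

In a suitable orthonormal basis for $|\cdot|_j$, the matrix $A_{j+1}$ is the conjugate of a rotation by ${\rm diag}(\kappa_j,\kappa_j^{-1})$, for some $\kappa_j\ge1$. The ratio of the norms $|\cdot|_j$ and $|\cdot|_{j+1}$ then lies in $[\kappa_j^{-1},\kappa_j]$. Computing the Hilbert--Schmidt norm of $A_{j+1}$ in two ways gives
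$$
\tfrac12s_{j+1}(\kappa_j^2-\kappa_j^{-2})=\|A_{j+1}\|_j-\|A_{j+1}\|_j^{-1}.
$$
Together with \eqref{pdnorm}, this shows that $\log\kappa_j$ and $\log\|B_j\|_j$ are both at most
$$
\lambda_j=\log\Big(1+\frac{8|D_{j-1}|}{s_js_{j+1}}\Big).
$$
By Lemma \ref{pdorbit}, $\lambda_j\le CK$ for all $j\ge2$. In each segment, $\lambda_j\le2^{-K/4}$ except for at most $K+2$ indices. Hence
$$
\sum_{j=2}^n\lambda_j\le Cn/K+CK^2.
$$

Now decompose a word of length at most $2^n$ as in Lemma \ref{blocks}, and estimate each block of level $j\ge2$ in the norm $|\cdot|_j$. The levels first increase and then decrease. So each level is used at most twice, and we pass between $|\cdot|_j$ and $|\cdot|_{j+1}$ at most twice. Therefore
$$
\log\Lambda_E(2^n)\le O_E(1)+4\sum_{j=2}^n\lambda_j\le O_{E,K}(1)+Cn/K.
$$
Taking $K$ large and recalling \eqref{dimS}, we obtain the theorem. \hfill$\Box$

\end{document}
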